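\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\K}{\mathcal K}
\newcommand{\KM}[1]{\mathcal K^{\langle #1\rangle}}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\Di}{\mathrm D}
\newcommand{\Ne}{\mathrm N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Spectral gaps and Weyl's law on Sierpi\'nski carpets]{Spectral gaps and oscillations in Weyl's law on generalized Sierpi\'nski carpets}
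\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are planar generalized Sierpi\'nski carpets on which the Laplacian has spectral gaps, with arbitrarily large ratio of consecutive eigenvalues. We also prove that Weyl's limit fails to exist for all but finitely many of the classical carpets whose central hole has relative size at least $\eps$, and for every sufficiently fine subdivision of an arbitrary generator. For all these carpets the periodic function in the heat trace asymptotics is nonconstant, and the spectral zeta function has nonreal poles. The proofs use harmonic coordinates and side averages, which yield estimates with constants independent of the carpet.

\bigskip
\noindent 2020 {\it MS Classification}: Primary: 28A80, 35P20; Secondary: 31C25, 60J60.
\end{abstract}

\maketitle

\section{Introduction}

Brownian motion on Sierpi\'nski carpets was constructed by Barlow and Bass \cite{BB89,BB99} and by Kusuoka and Zhou \cite{KZ}, and its uniqueness was settled in \cite{BBKT}. Its generator has discrete spectrum. The eigenvalue counting function $\cN(\lambda)$ is comparable to $\lambda^{d_s/2}$, where $d_s$ is the spectral dimension. For a Euclidean domain the quotient of these two quantities converges, by Weyl's law.

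On finitely ramified fractals this quotient typically oscillates. Fukushima and Shima \cite{FS} showed it for the gasket, Kigami and Lapidus \cite{KL} identified the periodic factor in general, and Barlow and Kigami \cite{BK} proved that this factor is nonconstant under symmetry assumptions. Some of these fractals have the stronger property of \emph{spectral gaps}, $\limsup_j\lambda_{j+1}/\lambda_j>1$. Strichartz \cite{Str} discovered its consequences for Fourier series; see also \cite{HSTZ}. These results rely on spectral decimation or on eigenfunctions supported in a single cell. Neither tool is available on a carpet.

For carpets, Hambly \cite{Ham} and Kajino \cite{Kaj10,Kaj14} proved that the heat trace behaves like $t^{-d_s/2}G(-\log t)$ with a periodic function $G$. Their arguments do not decide whether $G$ is constant. The same question decides whether the spectral zeta function studied in \cite{ST} has nonreal poles on the line $\operatorname{Re}s=d_s/2$. Oscillation of the heat kernel at individual points is known \cite{Kaj13}, but it might disappear after integration. Oscillations and gaps have been examined numerically in \cite{BHS,BKS}. To our knowledge, neither phenomenon has been established for any generalized Sierpi\'nski carpet.

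We show that both occur. Theorem \ref{th:gaps} gives an explicit sequence of carpets with spectral gaps, in which the counting function is known exactly. Theorem \ref{th:weyl} shows that oscillation needs no special design. It holds for all but finitely many of the classical carpets whose central hole has relative size at least $\eps$. It also holds for any generator once its squares are subdivided finely enough. Corollary \ref{cor:zeta} gives the consequences for $G$ and for the zeta function. The method needs a large length scaling factor $L$. It does not decide either question for the standard carpet, where $L=3$, and these cases remain open.

Proposition \ref{pro:unfold}, which gives the exact gap edge in Theorem \ref{th:gaps}(2), uses an idea of Kaleta, Olszewski and Pietruska-Pa{\l}uba \cite{KOP} for nested fractals. A consistent labelling of vertices folds the unbounded fractal onto one complex, and the free motion is folded onto the reflected one. On carpets the folding is made of reflections, and it already appears in \cite{BBKT}. We use the symmetry of the cells to transport one potential and its flux from a single cell to all cells. This gives harmonic coordinates and averages over sides that are consistent between neighbouring cells. Building potentials and flows by reflections, including a diagonal one, goes back to \cite{BB90}; see \cite{CCQ} for a recent use. Opening a gap by weakly coupled heavy regions and Dirichlet--Neumann bracketing is familiar from periodic media \cite{HL,Post}.

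The difficulty is that each cell of a carpet is a copy of the whole carpet. When the generator changes, the material it is made of changes too. The constants in the known Poincar\'e and Harnack inequalities depend on the generator, so they cannot be used as $L\to\infty$. We replace them by Proposition \ref{pro:theta}, a bound on the resistance diameter with absolute constants. It leads to Lemma \ref{lem:rect}, which compares a rectangle of cells with a Euclidean rectangle, with relative error tending to zero. Over a long range of energies the counting function then grows with exponent $1$ or $1/2$, and this is incompatible with a pure power $\lambda^{d_s/2}$.

Section \ref{sec:carpets} introduces the carpets and their Dirichlet forms. Section \ref{sec:fold} contains the folding construction and the resistance estimates. The main results are stated at the beginning of Section \ref{sec:eig} and proved at its end. Two elementary estimates are placed in the Appendix. Throughout, $c$ and $C$ denote positive constants that do not depend on the carpet.

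\section{Generalized Sierpi\'nski carpets}\label{sec:carpets}

Let $L\ge3$ be an integer, $Q_0=[0,1]^2$, $S\subsetneq\{0,\dots,L-1\}^2$ and $N=\#S$. Put $\Psi_s(x)=(x+s)/L$. The set $\bigcup_{s\in S}\Psi_s(Q_0)$ is the \emph{generator}, and $\K$ is the nonempty compact set with $\K=\bigcup_{s\in S}\Psi_s(\K)$.

\begin{definition}[\textbf{Generalized carpet}]
The set $\K$ is a \emph{generalized Sierpi\'nski carpet} if the following conditions hold.
\begin{enumerate}
\item The generator is invariant under all isometries of $Q_0$.
\item The generator has connected interior.
\item No $2\times2$ block meets $S$ in exactly two diagonally opposite elements.
\item The generator contains $\partial Q_0$.
\end{enumerate}
\end{definition}

Let $\KM M=L^M\K$ and $\KM\infty=\bigcup_{M\ge0}\KM M$. The set $\KM M$ is a union of $N^M$ integer translates of $\K$, called \emph{cells}. For $M\geq1$ it is also a union of $N^{M-1}$ translates of $\KM1$, called \emph{$1$-complexes}. Every cell contains the four sides of its unit square. We write $\mu$ for the Hausdorff measure, normalized to give mass one to each cell.

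A \emph{chain} is a sequence of distinct cells in which consecutive cells share a side. Let $\ell$ be the least number such that any two cells of $\KM1$ are joined in $\KM1$ by a chain of at most $\ell$ cells.

\begin{example}[\textbf{Classical carpets}]
The carpet $\K(L,k)$ is obtained by removing the central $k\times k$ block, where $k\geq1$ and $L-k=2w$ with an integer $w\ge1$. Here $N=4w(L-w)$ and $\ell\le4L$. The standard carpet is $\K(3,1)$.
\end{example}

\begin{example}[\textbf{Coarse carpets}]
Let $0<\eps<1$. We call a carpet \emph{$\eps$-coarse} if $N\le(1-\eps)L^2$ and $S$ is a disjoint union of rectangular blocks whose sides are all at least $\eps L$. There are at most $\eps^{-2}$ such blocks, so $\ell\le2\eps^{-2}L$.

If every square of a fixed generator is subdivided into $m\times m$ squares, the resulting carpets are $\eps$-coarse with $\eps$ independent of $m$. The carpet $\K(L,k)$ is $\eps^2$-coarse when $k,w\ge\eps L$.
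\end{example}

\begin{example}[\textbf{Carpets with a heavy centre}]\label{ex:heavy}
Let $n\ge2$ and $L=4n+1$, and index the squares by $(i,j)\in\{-2n,\dots,2n\}^2$. The carpet $\K_n$ is obtained by keeping
\begin{itemize}
\item the \emph{centre}, where $\max(|i|,|j|)\le n$;
\item the \emph{border}, where $\max(|i|,|j|)=2n$;
\item four \emph{necks}, where $ij=0$ and $n<\max(|i|,|j|)<2n$.
\end{itemize}
The centre has $(2n+1)^2$ squares, there are $20n-4$ other squares, and $\ell\le8n+1$.
\end{example}

Let $(\E,\F)$ be the Dirichlet form of the reflected Brownian motion on $\K$, and write $\E(f)=\E(f,f)$. We use the following known facts \cite{BB99,KZ,BBKT}; the formulation of (B2) and (B3) is that of \cite{Kaj23}.
\begin{itemize}
\item[(B1)] The form is regular and strongly local on $L^2(\K,\mu)$, and it has compact resolvent. Moreover $1\in\F\subset C(\K)$, and there is a least finite constant $\Theta$ such that
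\begin{equation}\label{eq:theta}
(\max f-\min f)^2\le\Theta\,\E(f),\qquad f\in\F.
\end{equation}
\item[(B2)] The form is invariant under the isometries of $Q_0$.
\item[(B3)] A continuous function $f$ belongs to $\F$ if and only if $f\circ\Psi_s\in\F$ for all $s\in S$. There is $\rho>1$ such that $\E(f)=\rho\sum_{s\in S}\E(f\circ\Psi_s)$.
\end{itemize}
As for any conservative Dirichlet form, $\F$ is an algebra, and
\begin{equation}\label{eq:lip}
\E\big(g(f_1,f_2)\big)\le\Lip(g)^2\big(\E(f_1)+\E(f_2)\big)
\end{equation}
whenever $g$ is Lipschitz on the range of $(f_1,f_2)$. We put
\[
\tau=N\rho,\qquad \alpha=\frac{d_s}2=\frac{\log N}{\log\tau}.
\]

Let $0=\lambda_1^\Ne<\lambda_2^\Ne\le\dots$ be the eigenvalues of the form. Let $0<\lambda_1^\Di\le\lambda_2^\Di\le\dots$ be the eigenvalues of its restriction to functions vanishing on $\partial Q_0$. For $*\in\{\Di,\Ne\}$ set $\cN^*(\lambda)=\#\{j:\lambda^*_j\le\lambda\}$.

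For a finite union of cells $\Omega$, let $\F_\Omega$ consist of the continuous functions whose restriction to each cell $\Delta\subset\Omega$ is a translate of an element of $\F$. Let $\E_\Delta(f)$ be the energy of that element, and put $\E_\Omega=\sum_{\Delta\subset\Omega}\E_\Delta$. The counting function of this form is $\cN^\Ne_\Omega$. If $\Omega$ is $\KM M$ or a rectangle of cells, then $\cN_\Omega^\Di$ refers to the zero condition on its outer perimeter. By (B3),
\begin{equation}\label{eq:scale}
\cN^*_{\KM M}(\lambda)=\cN^*(\tau^M\lambda).
\end{equation}

We use the min--max principle in the usual two ways. Cutting $\Omega$ into pieces can only increase the total Neumann count. Test functions carried by different pieces give a lower bound, provided their extensions by zero are continuous. Cutting $\KM M$ into cells yields
\begin{equation}\label{eq:brack}
N^M\cN^\Di(\lambda)\le\cN^\Di(\tau^M\lambda)\le\cN^\Ne(\tau^M\lambda)\le N^M\cN^\Ne(\lambda).
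\end{equation}
Since $\tau^\alpha=N$, it follows that the upper and lower limits in
\[
\Osc^*(\K):=\frac{\limsup_{\lambda\to\infty}\lambda^{-\alpha}\cN^*(\lambda)}{\liminf_{\lambda\to\infty}\lambda^{-\alpha}\cN^*(\lambda)}
\]
are positive and finite. Weyl's limit exists exactly when $\Osc^*(\K)=1$.

\section{Folding, harmonic coordinates and side averages}\label{sec:fold}

\subsection{The labelling and the projection}
Give the vertex $(i,j)\in\Z^2$ the label $(i\bmod2,\,j\bmod2)$. Every unit square of the grid carries all four labels, so exactly one isometry maps it onto $Q_0$ and preserves them. These isometries agree on common sides. Together they form the \emph{folding projection}
\[
\pi:\KM\infty\to\K,\qquad \pi(x)=\big(\dist(x_1,2\Z),\dist(x_2,2\Z)\big).
\]
For a cell $\Delta$, let $\widetilde\pi_\Delta$ be the label-preserving isometry of $Q_0$ onto the square of $\Delta$.

\begin{proposition}\label{pro:unfold}
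If $\lambda$ is a Neumann eigenvalue of $\K$, then so is $\tau^M\lambda$ for every $M\ge0$.
\end{proposition}

\begin{proof}
Let $\phi$ be an eigenfunction and $\Omega=\KM M$. By (B2), $\phi\circ\pi\in\F_\Omega$, and for $f\in\F_\Omega$
\[
\E_\Omega(\phi\circ\pi,f)=\sum_{\Delta\subset\Omega}\E(\phi,f\circ\widetilde\pi_\Delta)=\lambda\int_\Omega(\phi\circ\pi)f\,d\mu .
\]
Now apply \eqref{eq:scale}.
\end{proof}

\subsection{Unfolding a potential and its flux}
Let $h_1$ minimize $\E$ among functions equal to $0$ on the left side of $\K$ and to $1$ on the right side. By (B1) the minimizer exists and is unique, and $0\le h_1\le1$. Put
\[
R=1/\E(h_1),\qquad h_2(x_1,x_2)=h_1(x_2,x_1).
\]
Note that $R\le\Theta$. By uniqueness, the map $H=(h_1,h_2):\K\to Q_0$ commutes with the isometries of $Q_0$. It also maps each side into itself. The reflection $x_1\mapsto1-x_1$ sends $h_1$ to $1-h_1$ and fixes $h_2$, so $\E(h_1,h_2)=0$.

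\begin{definition}[\textbf{Harmonic coordinates}]
For $x$ in a cell $\Delta$ put $X(x)=\widetilde\pi_\Delta\big(H(\pi(x))\big)$.
\end{definition}

The definitions agree on common sides, so $X$ is continuous on $\KM\infty$. It maps each cell into its own square and each side into itself. If $g$ is Lipschitz on the square of $\Delta$, then \eqref{eq:lip} and the orthogonality of $h_1,h_2$ give
\begin{equation}\label{eq:X}
\E_\Delta(g\circ X)\le\frac{2\Lip(g)^2}R,\qquad\text{and}\qquad \E_\Delta(g\circ X)=\frac{|\nabla g|^2}R\quad\text{for affine }g.
\end{equation}

We next unfold the flux of $h_1$. Suppose $f\in\F$ vanishes on the left side and is nonnegative on the right side. For $t>0$ the function $(h_1+tf)\wedge1$ competes with $h_1$, so $\E(h_1+tf)\ge\E(h_1)$. Hence $\E(h_1,f)\ge0$.

It follows that $f\mapsto R\,\E(h_1,h_1f)$ is a positive functional on $\F$ which depends only on the values of $f$ on the right side. It takes the value $1$ at $f=1$. Thus it is integration against a probability measure $\omega$ on that side, and $\omega$ is symmetric about the midpoint.

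\begin{definition}[\textbf{Side averages}]
For a side $e$ of a cell, $m_e(f)$ is the integral of $f$ against the isometric copy of $\omega$ on $e$.
\end{definition}

By the symmetry of $\omega$, two cells sharing a side assign the same average to it. For a given cell we write
\[
\delta_1f=m_{\rm right}(f)-m_{\rm left}(f),\qquad \delta_2f=m_{\rm top}(f)-m_{\rm bottom}(f).
\]

\begin{lemma}\label{lem:sides}
For $f\in\F$ and any two sides $e,e'$ of $\K$,
\begin{gather}
(\delta_1f)^2+(\delta_2f)^2\le R\,\E(f),\label{eq:bessel}\\
|m_e(f)-m_{e'}(f)|\le2\sqrt{R\,\E(f)}.\label{eq:turn}
\end{gather}
\end{lemma}

\begin{proof}
By reflection, $m_{\rm left}(f)=-R\,\E(h_1,(1-h_1)f)$. Therefore $\delta_1f=R\,\E(h_1,f)$, and likewise $\delta_2f=R\,\E(h_2,f)$. So \eqref{eq:bessel} is Bessel's inequality. It also gives \eqref{eq:turn} for opposite sides.

For adjacent sides we may take $e$ to be the left side and $e'$ the bottom. We fold along the diagonal. The function $u(x_1,x_2)=f(x_1,x_2)-f(x_2,x_1)$ vanishes on the diagonal, and $\E(u)\le4\E(f)$. Put $v=u\mathbf 1_{\{x_2>x_1\}}$. We claim that $v\in\F$ and $\E(v)\le\E(u)$.

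For $t>0$, the function $u_t=\operatorname{sgn}(u)(|u|-t)_+$ vanishes near the diagonal. By regularity, $v_t=u_t\mathbf 1_{\{x_2>x_1\}}$ is the product of $u_t$ and a cut-off function from $\F$. The functions $v_t$ and $u_t-v_t$ have disjoint supports, so $\E(v_t)\le\E(u_t)\le\E(u)$. The claim follows by lower semicontinuity as $t\to0$.

Now $v=u$ on the left side and $v=0$ on the right side. Hence $m_e(f)-m_{e'}(f)=m_e(u)=-\delta_1v$, and \eqref{eq:bessel} applied to $v$ finishes the proof.
\end{proof}

\subsection{Resistance estimates with absolute constants}
The first estimate is the familiar shorting and cutting bound (cf.\ \cite{BB90,BB99}). We include its short proof.

\begin{lemma}\label{lem:rho}
Let $q_i$ be the number of cells in the $i$-th column of $\KM1$, and let $q$ be the number of complete rows. Then
\[
\frac{L^2}N\le\sum_{i=1}^L\frac1{q_i}\le\rho\le\frac Lq .
\]
\end{lemma}

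\begin{proof}
The first inequality is Cauchy--Schwarz. By (B3), the least energy on $\KM1$ of a function equal to $0$ on the left side and to $1$ on the right side is $1/(\rho R)$.

Put $T=\sum_i1/q_i$. Let $g$ be the piecewise affine function with $g(0)=0$ that increases by $1/(q_iT)$ across the $i$-th column. By \eqref{eq:X}, $g(X_1)$ has energy $1/(TR)$. Thus $\rho\ge T$.

For the minimizer, the numbers $\delta_1$ add up to $1$ along each complete row. By \eqref{eq:bessel}, such a row carries energy at least $1/(LR)$. Thus $1/(\rho R)\ge q/(LR)$.
\end{proof}

Partition the right side of $\K$ into intervals $I_1,\dots,I_L$ of length $1/L$, and put $\gamma=\max_j\omega(I_j)\le1$.

\begin{lemma}\label{lem:gamma}
We have $\gamma^2\le C\rho/\log L$.
\end{lemma}

\begin{proof}
Let $\xi_0$ be the midpoint of $LI_j$. Choose a logarithmic cut-off $g:\mathbb R^2\to[0,1]$ which equals $1$ for $|\xi-\xi_0|\le1$, vanishes for $|\xi-\xi_0|\ge L$, and satisfies
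\[
|\nabla g(\xi)|\le\frac{C}{(1+|\xi-\xi_0|)\log L}.
\]
The function $\chi(x)=g(X(Lx))$ equals $1$ on $I_j$ and $0$ on the left side. Summing \eqref{eq:X} over the cells of $\KM1$ gives $\E(\chi)\le C\rho/(R\log L)$. By \eqref{eq:bessel}, $\omega(I_j)^2\le(\delta_1\chi)^2\le R\,\E(\chi)$.
\end{proof}

\begin{proposition}\label{pro:theta}
Every generalized Sierpi\'nski carpet satisfies
\begin{equation}\label{eq:key}
\big(\sqrt\rho-1-2\sqrt\gamma\big)\sqrt\Theta\le4\sqrt{\ell R}.
\end{equation}
In particular:
\begin{enumerate}
\item if $\rho\ge36$, then $\Theta\le64\,\ell R/\rho$;
\item if $\K$ is $\eps$-coarse and $L$ is large in terms of $\eps$, then $\Theta\le C\eps^{-4}LR$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $m=m_{\rm right}$ and $f_s=f\circ\Psi_s$, so that $\sum_s\E(f_s)=\E(f)/\rho$. Join $s,s'\in S$ by a chain of at most $\ell$ cells. Consecutive cells have a common side average. Applying \eqref{eq:turn} once in each cell and then Cauchy--Schwarz, we get
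\begin{equation}\label{eq:chain}
|m(f_s)-m(f_{s'})|\le2\sqrt{\ell R\,\E(f)/\rho}.
\end{equation}

Let $s_j\in S$ correspond to the square whose right side contains $I_j$. By \eqref{eq:theta}, we have $|f-m(f_{s_j})|\le\sqrt{\Theta\E(f_{s_j})}$ on $I_j$. Since $\sum_j\omega(I_j)^2\le\gamma$,
\[
\Big|m(f)-\sum_j\omega(I_j)\,m(f_{s_j})\Big|\le\sum_j\omega(I_j)\sqrt{\Theta\E(f_{s_j})}\le\sqrt{\gamma\Theta\,\E(f)/\rho}.
\]
Together with \eqref{eq:chain}, this shows that for every $s\in S$
\begin{equation}\label{eq:step}
|m(f)-m(f_s)|\le B\sqrt{\E(f)/\rho},\qquad B:=\sqrt{\gamma\Theta}+2\sqrt{\ell R}.
\end{equation}

Given $x\in\K$, choose compositions $\Psi^{(n)}=\Psi_{t_1}\circ\dots\circ\Psi_{t_n}$ with $x\in\Psi^{(n)}(\K)$ for all $n$. Then $m(f\circ\Psi^{(n)})\to f(x)$ by continuity, and $\E(f\circ\Psi^{(n)})\le\rho^{-n}\E(f)$. Summing \eqref{eq:step} over $n$ gives
\[
|f(x)-m(f)|\le\frac{B\sqrt{\E(f)}}{\sqrt\rho-1}.
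\]
Hence $(\sqrt\rho-1)\sqrt\Theta\le2B$. Since $\Theta$ is finite, this is \eqref{eq:key}.

If $\rho\ge36$, then $\sqrt\rho-1-2\sqrt\gamma\ge\sqrt\rho/2$, which gives (1). It gives (2) as well in this case, because $\ell\le2\eps^{-2}L$.

Suppose that $\K$ is $\eps$-coarse and $\rho<36$. Lemma \ref{lem:rho} gives $\sqrt\rho-1\ge(1-\eps)^{-1/2}-1\ge\eps/2$. Lemma \ref{lem:gamma} gives $2\sqrt\gamma\le\eps/4$ for large $L$. So (2) follows from \eqref{eq:key}.
\end{proof}

\section{Eigenvalues of the Laplacian on generalized carpets}\label{sec:eig}

\subsection{Main results}
The Laplacian on $\KM\infty$ is the nonnegative operator associated with the closure of the form $\sum_\Delta\E_\Delta$ on compactly supported functions.

\begin{theorem}\label{th:gaps}
There is $c>0$ such that, for all large $n$, the carpet $\K_n$ of Example \ref{ex:heavy} satisfies
\begin{equation}\label{eq:ratio}
\lambda_2^\Ne\ge cn\,\lambda_1^\Di>\lambda_1^\Di .
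\end{equation}
With $I=(\lambda_1^\Di,\lambda_2^\Ne)$, the following hold.
\begin{enumerate}
\item For $M\ge0$ and $\lambda\in\tau^MI$ we have $\cN^\Di(\lambda)=\cN^\Ne(\lambda)=N^M$. Consequently, for $*\in\{\Di,\Ne\}$ and $M\ge1$,
\[
\lambda^*_{N^M+1}\ge cn\,\lambda^*_{N^M},\qquad\text{and}\qquad\Osc^*(\K_n)\ge(cn)^{1/2}.
\]
\item For $M\geq0$ we have $\lambda^\Ne_{N^M+1}=\tau^M\lambda_2^\Ne$.
\item The spectrum of the Laplacian on $\KM\infty$ is disjoint from $\bigcup_{M\in\Z}\tau^MI$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:weyl}
For every $\eps\in(0,1)$ there is $L_0$ with the following property. Suppose that $L\ge L_0$, and that $\K$ is either $\eps$-coarse or equal to $\K(L,k)$ with $k\ge\eps L$. Then $\lambda^{-d_s/2}\cN^*(\lambda)$ has no limit as $\lambda\to\infty$, for either boundary condition.
\end{theorem}

To state the consequences we recall a result of Hambly and Kajino \cite{Ham,Kaj10,Kaj14}. For every generalized carpet there are $\eta>0$ and a continuous, positive, $\log\tau$-periodic function $G$ such that
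\begin{equation}\label{eq:trace}
Z(t):=\sum_je^{-t\lambda_j^\Di}=t^{-\alpha}G(-\log t)+O(t^{-\alpha+\eta}),\qquad t\to0.
\end{equation}

\begin{corollary}\label{cor:zeta}
For all carpets in Theorems \ref{th:gaps} and \ref{th:weyl}, the function $G$ is nonconstant. The meromorphic continuation of $\zeta(s)=\sum_j(\lambda_j^\Di)^{-s}$ has a nonreal pole on the line $\operatorname{Re}s=d_s/2$. For the carpets of Theorem \ref{th:gaps} it has infinitely many such poles.
\end{corollary}

\begin{proof}
If $G$ were constant, Karamata's Tauberian theorem would give $\Osc^\Di(\K)=1$. So $G$ is nonconstant.

By \eqref{eq:trace}, the function $\Gamma(s)\zeta(s)$ differs from
\[
\frac1{1-\tau^{\alpha-s}}\int_0^{\log\tau}e^{-(s-\alpha)u}G(u)\,du
\]
by a function holomorphic in $\operatorname{Re}s>\alpha-\eta$. The residue at $\alpha+2\pi ij/\log\tau$ is the $j$-th Fourier coefficient of $G$. This gives a nonreal pole.

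By \eqref{eq:brack}, the functions $N^{-M}\cN^\Di(\tau^M\lambda)$ increase with $M$ to a finite limit $\nu(\lambda)$. By \eqref{eq:trace}, the Laplace--Stieltjes transform of $\nu$ is $t^{-\alpha}G(-\log t)$. If $G$ were a trigonometric polynomial, $\nu$ would agree almost everywhere with a finite combination of complex powers of $\lambda$. Such a combination is real analytic on $(0,\infty)$. For $\K_n$ this is impossible, since $\nu=1$ on $I$ and $\nu=N$ on $\tau I$.
\end{proof}

The theorems are proved after two auxiliary lemmas.

\subsection{Auxiliary eigenvalue estimates}

\begin{lemma}\label{lem:heavy}
For large $n$, the carpet $\K_n$ satisfies
\[
\lambda_1^\Di\le\frac{C\tau}{n^3R}\qquad\text{and}\qquad\lambda_2^\Ne\ge\frac{c\,\tau}{n^2R}.
\]
\end{lemma}

\begin{proof}
We work on $\Omega=\KM1$ and use \eqref{eq:scale}. Let $g$ equal $1$ on $[0,n+\frac12]$, vanish on $[2n-\frac12,\infty)$, and be affine in between. Put
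\[
f=g\big(\max(|X_1-L/2|,|X_2-L/2|)\big).
\]
Then $f=1$ on the centre and $f=0$ on the border. On each neck cell $f$ is an affine function of $X$ with slope $1/(n-1)$. By \eqref{eq:X}, $\E_\Omega(f)=4/((n-1)R)$. Since $\|f\|_2^2\ge(2n+1)^2$, the first bound follows.

There are $n-1$ columns with only three cells, so Lemma \ref{lem:rho} gives $\rho\ge(n-1)/3$. By Proposition \ref{pro:theta}(1), $\Theta\le CR$ for large $n$.

Take any $f\in\F_\Omega$, and let $f_\Delta$ be its mean on the cell $\Delta$. Let $W$ be the sum of $(f_\Delta-f_{\Delta'})^2$ over all unordered pairs of cells sharing a side. Such cells have a common point, so \eqref{eq:theta} gives $W\le8\Theta\,\E_\Omega(f)$.

Let $\bar f$ be the mean of $f$ on the centre. The Poincar\'e inequality for a square grid (see the Appendix) bounds the sum of $(f_\Delta-\bar f)^2$ over the centre by $Cn^2W$. Each of the other $20n-4$ cells is joined to every cell of the centre by a chain of at most $\ell\le8n+1$ cells. Hence it satisfies $(f_\Delta-\bar f)^2\le\ell W$. Therefore
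\[
\|f-\bar f\|_2^2\le2\sum_\Delta(f_\Delta-\bar f)^2+2\Theta\,\E_\Omega(f)\le Cn^2R\,\E_\Omega(f),
\]
which is the second bound.
\end{proof}

For positive integers $a,b$ and integers $i,j\ge0$, write $\kappa_{ij}=\pi^2(i^2/a^2+j^2/b^2)$.

\begin{lemma}\label{lem:rect}
There are absolute constants $c_0,C_0>0$ such that the following holds for every carpet. Let $\Omega$ be a rectangle of $a\times b$ cells, let $\lambda>0$, and suppose that $\sigma:=\sqrt{\Theta\lambda}\le c_0$. Put $\Lambda_\pm=(1\pm C_0\sigma)R\lambda$. Then
\begin{align}
\cN^\Ne_\Omega(\lambda)&\le\#\{i,j\ge0:\kappa_{ij}\le\Lambda_+\},\label{eq:up}\\
\cN^\Di_\Omega(\lambda)&\ge\#\{i,j\ge1:\kappa_{ij}\le\Lambda_-\}.\label{eq:low}
\end{align}
If the zero condition is imposed only on the two sides of length $b$, the number of eigenvalues not exceeding $\lambda$ is at least
\begin{equation}\label{eq:mixed}
\#\{i\ge1:\kappa_{i0}\le\Lambda_-\}.
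\end{equation}
\end{lemma}

\begin{proof}
Note that $R\lambda\le\sigma^2$. Given $f\in\F_\Omega$, define two functions on the set of cells:
\[
u(\Delta)=\tfrac12\big(m_{\rm left}(f)+m_{\rm right}(f)\big),\qquad v(\Delta)=\tfrac12\big(m_{\rm bottom}(f)+m_{\rm top}(f)\big).
\]
For horizontal neighbours, the increment of $u$ is the mean of the two values of $\delta_1f$. For vertical neighbours, the increment of $v$ is the mean of the two values of $\delta_2f$. With the notation of the Appendix, \eqref{eq:bessel} and \eqref{eq:theta} give
\begin{gather*}
\|\nabla_1u\|^2+\|\nabla_2v\|^2\le R\,\E_\Omega(f),\\
\|u-v\|\le\sqrt{\Theta\E_\Omega(f)},\qquad \|f\|_2\le\|u\|+\sqrt{\Theta\E_\Omega(f)}.
\end{gather*}
Apply Lemma \ref{lem:grid} with $\Lambda=R\lambda(1-3\sigma)^{-2}$. On a subspace of $\F_\Omega$ of codimension at most $J(\Lambda)$ we obtain
\[
\|f\|_2\le\big(\sqrt{R/\Lambda}+2\sqrt\Theta\big)\sqrt{\E_\Omega(f)}=(1-\sigma)\sqrt{\E_\Omega(f)/\lambda}.
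\]
Hence $\cN_\Omega^\Ne(\lambda)\le J(\Lambda)$. For $x\in[0,\pi]$, the bound $4\sin^2(x/2)\le\Lambda$ implies $x^2\le(1+C\Lambda)\,4\sin^2(x/2)$. This gives \eqref{eq:up}.

For the lower bounds, take a trigonometric polynomial $g$ as in Lemma \ref{lem:trig} with $\Lambda=\Lambda_-\le\sigma^2$. We use $g\circ X$ as a test function. It satisfies the required boundary condition, because $X$ maps each side into itself. Each cell has mass one and is mapped into its own square, so \eqref{eq:trig1} gives
\[
\|g\circ X\|_2\ge(1-C\sigma)\|g\|_2 .
\]
On each unit square $Q$, write $g$ as an affine function with gradient $(\nabla g)_Q$ plus a remainder. Apply \eqref{eq:X} to both parts and sum over $Q$. By \eqref{eq:trig2},
\[
\sqrt{R\,\E_\Omega(g\circ X)}\le\|\nabla g\|_2+C\Lambda_-\|g\|_2\le(1+C\sigma)\sqrt{\Lambda_-}\,\|g\|_2 .
\]
Choose $C_0$ large and then $c_0$ small. Then $g\mapsto g\circ X$ is injective, and the Rayleigh quotient on its range is at most $\lambda$. The two spaces of polynomials in Lemma \ref{lem:trig} give \eqref{eq:low} and \eqref{eq:mixed}.
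\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{th:gaps}]
Lemma \ref{lem:heavy} gives \eqref{eq:ratio}. For $\lambda\in I$ we have $\cN^\Di(\lambda)\ge1=\cN^\Ne(\lambda)$. So all four quantities in \eqref{eq:brack} equal $N^M$, and the bound on the ratio of eigenvalues follows. Comparing the two ends of $\tau^MI$ gives $\Osc^*(\K_n)\ge(cn)^\alpha$. Here $\alpha\ge1/2$, since $\rho\le L\le N$. This proves (1).

By (1), $\lambda^\Ne_{N^M}<\tau^M\lambda_2^\Ne\le\lambda^\Ne_{N^M+1}$. The middle number is an eigenvalue by Proposition \ref{pro:unfold}. This proves (2).

For (3), let $A_m$ be the operator on $\KM m$ with the zero condition on the top and right sides only. Its counting function lies between $\cN^\Di_{\KM m}$ and $\cN^\Ne_{\KM m}$. By (1) and \eqref{eq:scale}, it has no spectrum in $\tau^MI$ once $m\ge-M$.

After extension by zero, the form domains of the operators $A_m$ increase, and their union is a form core for the Laplacian $A$ on $\KM\infty$. Hence $(A_m+1)^{-1}\oplus0\to(A+1)^{-1}$ strongly. An open interval that is free of spectrum for all large $m$ remains so under a strong limit of bounded self-adjoint operators.
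\end{proof}

\begin{proof}[Proof of Theorem \ref{th:weyl}]
Suppose the assertion fails. Then there is a sequence of carpets as in the statement with $L\to\infty$ and $\Osc^*=1$. After passing to a subsequence and decreasing $\eps$, we are in one of two cases. Below, $o(1)$ refers to this sequence.

\smallskip
\textsc{Case 1.} \emph{All the carpets are $\eps$-coarse.} Define $\beta_1,\beta_2$ by
\[
R\beta_1=L^{-7/4},\qquad R\beta_2=L^{-5/4}.
\]
By Proposition \ref{pro:theta}(2), $\Theta\beta_i\to0$. Each $1$-complex is a union of rectangles of $a\times b$ cells with $a,b\ge\eps L$, so $\min(a,b)^2R\beta_i\to\infty$.

Counting lattice points in a quarter ellipse, we see that the right-hand sides of \eqref{eq:up} and \eqref{eq:low} at $\lambda=\beta_i$ are both $(1+o(1))\,abR\beta_i/(4\pi)$. Cut $\KM M$ into these rectangles. We obtain, uniformly in $M\ge1$,
\[
\cN^*(\tau^M\beta_i)=(1+o(1))\,N^M\frac{R\beta_i}{4\pi}.
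\]
Since $\tau^\alpha=N$, letting $M\to\infty$ gives
\[
\Osc^*(\K)\ge(1+o(1))(\beta_2/\beta_1)^{1-\alpha}=(1+o(1))L^{(1-\alpha)/2}.
\]
By Lemma \ref{lem:rho}, $\tau\ge L^2$, and so $L^\alpha\le\sqrt N$. Therefore
\[
L^{(1-\alpha)/2}\ge(L^2/N)^{1/4}\ge(1-\eps)^{-1/4}>1,
\]
a contradiction.

\smallskip
\textsc{Case 2.} \emph{The carpets are $\K(L,k)$ with $r:=L/w\to\infty$.} There are $k$ columns with $2w$ cells each, and there are $2w$ complete rows. So Lemma \ref{lem:rho} gives $r/4\le\rho\le r/2$. By Proposition \ref{pro:theta}(1), $\Theta\le CwR$. Now define $\beta_1,\beta_2$ by
\[
R\beta_1=r^{1/2}L^{-2},\qquad R\beta_2=r^{3/2}L^{-2}=r^{-1/2}w^{-2}.
\]
Then $\Theta\beta_i\to0$, $w^2R\beta_i\to0$ and $k^2R\beta_i\to\infty$.

Each $1$-complex consists of four $w\times w$ corners and four $k\times w$ bars. Whenever two $1$-complexes share a side, we merge the two bars along that side. This cuts $\KM M$ into $4N^{M-1}$ corners and $S_M\ge2N^{M-1}$ \emph{strips} of length $k$ and width $w$ or $2w$. A strip meets the rest of $\KM M$ only along its two ends. Thus the test functions counted in \eqref{eq:mixed} extend continuously by zero.

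At $\lambda=\beta_i$, the bound \eqref{eq:up} equals $1$ for a corner. For a strip, only $j=0$ contributes to \eqref{eq:up}. So for a strip both \eqref{eq:up} and \eqref{eq:mixed} equal
\[
(1+o(1))\,\frac{k\sqrt{R\beta_i}}\pi,
\]
and this number tends to infinity. For the Dirichlet problem we discard the $4L^{M-1}$ strips along the outer perimeter. Since $N>L$, their proportion tends to zero as $M\to\infty$. Hence, uniformly in all sufficiently large $M$,
\[
\cN^*(\tau^M\beta_i)=(1+o(1))\,S_M\frac{k\sqrt{R\beta_i}}\pi .
\]
Comparing $i=1$ with $i=2$ gives $\Osc^*(\K)\ge(1+o(1))\,r^{\alpha-1/2}$.

Put $x=\log r$ and $y=\log(2w)\ge\log2$. From $2wL\le N\le4wL$ and $\rho\le r/2$ we get $N/\rho\ge(2w)^2$ and $N\rho\le(2L)^2=(2wr)^2$. Therefore
\[
\Big(\alpha-\frac12\Big)\log r=\frac{x\log(N/\rho)}{2\log(N\rho)}\ge\frac{xy}{2(x+y)}\ge\frac{\min(x,y)}4\ge\frac{\log2}4 .
\]
Thus $\Osc^*(\K)\ge2^{1/4}+o(1)$, again a contradiction.
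\end{proof}

\appendix
\section{}

We collect the two estimates used in Lemma \ref{lem:rect}. Neither involves the carpet.

For a function $u$ on an $a\times b$ grid, let $\|u\|$ be its $\ell^2$ norm. Let $\nabla_1u$ and $\nabla_2u$ be its increments along horizontal and vertical edges. Denote by $\hat u_{ij}$, for $0\le i<a$ and $0\le j<b$, its coefficients in the orthonormal discrete cosine basis. Then
\[
\|\nabla_1u\|^2=\sum_{i,j}s_i\hat u_{ij}^2,\qquad \|\nabla_2u\|^2=\sum_{i,j}t_j\hat u_{ij}^2,
\]
where $s_i=4\sin^2\frac{\pi i}{2a}$ and $t_j=4\sin^2\frac{\pi j}{2b}$. In particular, the Poincar\'e constant of an $a\times a$ grid is at most $a^2/4$. Put $J(\Lambda)=\#\{(i,j):s_i+t_j\le\Lambda\}$.

\begin{lemma}\label{lem:grid}
Let $\Lambda>0$, and suppose that $\hat u_{ij}=0$ whenever $s_i+t_j\le\Lambda$. Then for every function $v$ on the grid
\[
\|u\|\le\Lambda^{-1/2}\big(\|\nabla_1u\|^2+\|\nabla_2v\|^2\big)^{1/2}+\|u-v\|.
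\]
\end{lemma}

\begin{proof}
The triangle inequality in $\mathbb R^2$ gives
\[
\sqrt{s_i+t_j}\,|\hat u_{ij}|\le\big(s_i\hat u_{ij}^2+t_j\hat v_{ij}^2\big)^{1/2}+\sqrt{t_j}\,|\hat u_{ij}-\hat v_{ij}|.
\]
For the indices with $s_i+t_j>\Lambda$, divide by $\sqrt{s_i+t_j}$ and take $\ell^2$ norms.
\end{proof}

In the next lemma, $Q$ ranges over the unit grid squares of $[0,a]\times[0,b]$, and the subscript $Q$ denotes the Lebesgue mean over $Q$.

\begin{lemma}\label{lem:trig}
Let $0<\Lambda\le1$. Let $g$ be a linear combination either of the functions $\sin(\pi i\xi_1/a)\sin(\pi j\xi_2/b)$ with $\kappa_{ij}\le\Lambda$, or of the functions $\sin(\pi i\xi_1/a)$ with $\kappa_{i0}\le\Lambda$. Then $\|\nabla g\|_2^2\le\Lambda\|g\|_2^2$, and
\begin{align}
\sum_Q\sup_Q|g-g_Q|^2&\le C\Lambda\|g\|_2^2,\label{eq:trig1}\\
\sum_Q\sup_Q|\nabla g-(\nabla g)_Q|^2&\le C\Lambda^2\|g\|_2^2.\label{eq:trig2}
\end{align}
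\end{lemma}

\begin{proof}
By orthogonality, $\|\nabla^mg\|_2^2\le\Lambda^m\|g\|_2^2$ for every $m\geq1$. On a unit square, the Sobolev and Poincar\'e inequalities give
\[
\sup_Q|\phi-\phi_Q|^2\le C\int_Q\big(|\nabla\phi|^2+|\nabla^2\phi|^2\big).
\]
Apply this to $g$ and to its first derivatives, and sum over $Q$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB89} M.~T. Barlow, R.~F. Bass, \emph{The construction of Brownian motion on the Sierpinski carpet}, Ann. Inst. H. Poincar\'e Probab. Statist. 25 (1989), 225--257.
\bibitem{BB90} M.~T. Barlow, R.~F. Bass, \emph{On the resistance of the Sierpi\'nski carpet}, Proc. Roy. Soc. London Ser. A 431 (1990), 345--360.
\bibitem{BB99} M.~T. Barlow, R.~F. Bass, \emph{Brownian motion and harmonic analysis on Sierpinski carpets}, Canad. J. Math. 51 (1999), 673--744.
\bibitem{BBKT} M.~T. Barlow, R.~F. Bass, T. Kumagai, A. Teplyaev, \emph{Uniqueness of Brownian motion on Sierpi\'nski carpets}, J. Eur. Math. Soc. 12 (2010), 655--701.
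\bibitem{BK} M.~T. Barlow, J. Kigami, \emph{Localized eigenfunctions of the Laplacian on p.c.f. self-similar sets}, J. London Math. Soc. 56 (1997), 320--332.
\bibitem{BKS} M. Begu\'e, T. Kalloniatis, R.~S. Strichartz, \emph{Harmonic functions and the spectrum of the Laplacian on the Sierpinski carpet}, Fractals 21 (2013), 1350002.
\bibitem{BHS} T. Berry, S.~M. Heilman, R.~S. Strichartz, \emph{Outer approximation of the spectrum of a fractal Laplacian}, Experiment. Math. 18 (2009), 449--480.
\bibitem{CCQ} S. Cao, Z.-Q. Chen, H. Qiu, \emph{Homogenization of anisotropic diffusion on pre-Sierpi\'nski carpets}, arXiv:2609.04936.
\bibitem{FS} M. Fukushima, T. Shima, \emph{On a spectral analysis for the Sierpinski gasket}, Potential Anal. 1 (1992), 1--35.
\bibitem{Ham} B.~M. Hambly, \emph{Asymptotics for functions associated with heat flow on the Sierpinski carpet}, Canad. J. Math. 63 (2011), 153--180.
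\bibitem{HSTZ} K.~E. Hare, B.~A. Steinhurst, A. Teplyaev, D. Zhou, \emph{Disconnected Julia sets and gaps in the spectrum of Laplacians on symmetric finitely ramified fractals}, Math. Res. Lett. 19 (2012), 537--553.
\bibitem{HL} R. Hempel, K. Lienau, \emph{Spectral properties of periodic media in the large coupling limit}, Comm. Partial Differential Equations 25 (2000), 1445--1470.
\bibitem{Kaj10} N. Kajino, \emph{Spectral asymptotics for Laplacians on self-similar sets}, J. Funct. Anal. 258 (2010), 1310--1360.
\bibitem{Kaj13} N. Kajino, \emph{Non-regularly varying and non-periodic oscillation of the on-diagonal heat kernels on self-similar fractals}, Contemp. Math. 601 (2013), 165--194.
\bibitem{Kaj14} N. Kajino, \emph{Log-periodic asymptotic expansion of the spectral partition function for self-similar sets}, Comm. Math. Phys. 328 (2014), 1341--1370.
\bibitem{Kaj23} N. Kajino, \emph{An elementary proof that walk dimension is greater than two for Brownian motion on Sierpi\'nski carpets}, Bull. London Math. Soc. 55 (2023), 508--521.
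\bibitem{KOP} K. Kaleta, M. Olszewski, K. Pietruska-Pa{\l}uba, \emph{Reflected Brownian motion on simple nested fractals}, Fractals 27 (2019), 1950104.
\bibitem{KL} J. Kigami, M.~L. Lapidus, \emph{Weyl's problem for the spectral distribution of Laplacians on p.c.f. self-similar fractals}, Comm. Math. Phys. 158 (1993), 93--125.
\bibitem{KZ} S. Kusuoka, X.~Y. Zhou, \emph{Dirichlet forms on fractals: Poincar\'e constant and resistance}, Probab. Theory Related Fields 93 (1992), 169--196.
\bibitem{Post} O. Post, \emph{Periodic manifolds with spectral gaps}, J. Differential Equations 187 (2003), 23--45.
\bibitem{ST} B.~A. Steinhurst, A. Teplyaev, \emph{Existence of a meromorphic extension of spectral zeta functions on fractals}, Lett. Math. Phys. 103 (2013), 1377--1388.
\bibitem{Str} R.~S. Strichartz, \emph{Laplacians on fractals with spectral gaps have nicer Fourier series}, Math. Res. Lett. 12 (2005), 269--274.
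\end{thebibliography}

\end{document}
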